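\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\theoremstyle{definition}
\newtheorem*{definition-nono}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\hl}{\widehat{\lambda}}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\delta}
\newcommand{\vp}{\varphi}
\numberwithin{equation}{section}

\title[Singular Points on the Veronese Curve]{Singular Points on the Veronese Curve and the Optimality of the Davenport--Schmidt Bounds}
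\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1969, Davenport and Schmidt bounded the uniform exponents of the points $(\xi,\dots,\xi^n)$. They proved that $\hw_n(\xi)\leq 2n-1$ for transcendental $\xi$, and that $\xi$ is approximable by algebraic integers of degree at most $n$ with exponent about $n/2$. Both bounds are a factor $2$ away from the generic values.
We show that over $\F_q((1/T))$ this factor cannot be improved. For infinitely many $n$, we construct transcendental series with $\hw_n(\xi)\geq 2n-3\sqrt n$, and series whose exponent of approximation by algebraic integers is at most $n/2+O(\sqrt n)$.

We also prove that $\hw_n(\xi)\leq 2n-\sqrt n/18$ for $n\geq500$, over $\R$ and over $\F_q((1/T))$. This improves a theorem of Po\"els, and in positive characteristic its second term has the optimal order. For uniform approximation by algebraic numbers, we replace $2n$ by $15n/8$. For real $S$-numbers, we improve both bounds of Davenport and Schmidt by a constant factor.
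\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary of the results}

This article is concerned with how singular a transcendental point of the Veronese curve $\{(\xi,\dots,\xi^n)\}$ can be. In dynamical terms, we ask how fast a diagonal orbit starting on this curve can diverge in the space of lattices. The known upper bounds differ from Dirichlet's lower bounds by a factor tending to $2$. This factor also limits what is known about approximation by algebraic integers.

Theorem~\ref{thm: A} shows that in positive characteristic the factor $2$ is attained as $n\to\infty$. Theorems~\ref{thm: B} and~\ref{thm: C} go in the opposite direction, and hold for real numbers as well as for power series. The first lowers the factor to $15/8$ for irreducible polynomials. The second shows that a point can come close to the factor $2$ only if it is extremely well approximable in a much smaller degree. Together, Theorems~\ref{thm: A} and~\ref{thm: C} determine the optimal exponent in Gelfond's criterion in positive characteristic, for infinitely many degrees, up to the constant in its second term.

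Section~\ref{sec: applications} contains applications to Hausdorff dimension and to approximation of real numbers by algebraic integers. We do not settle Wirsing's conjecture, nor do we compute the dimension of the set of singular points on the Veronese curve.

\subsection{Historical context}

Let $g_t=\mathrm{diag}(e^{nt},e^{-t},\dots,e^{-t})$, and let $u_\xi$ be the unipotent matrix with first row $(1,\xi,\dots,\xi^n)$ whose other rows are those of the identity. The orbit $g_tu_\xi\Z^{n+1}$ diverges exactly when $(\xi,\dots,\xi^n)$ is singular. The size of the set of such $\xi$ was asked for by Bugeaud, Cheung and Chevallier~\cite{BCC}. It motivates the work of Khalil~\cite{Khalil} on divergent orbits starting from curves, which is our point of departure. The interest comes from Wirsing's problem on approximation by algebraic numbers~\cite{Wirsing}, because every counterexample gives a singular point~\cite{BL}.

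What matters in Wirsing's problem and its variants is the speed of divergence. If $\ell(t)$ is the length of a shortest non-zero vector of $g_tu_\xi\Z^{n+1}$, then
\[
\liminf_{t\to\infty}\frac{-\log \ell(t)}{t}=\frac{\hw_n(\xi)-n}{\hw_n(\xi)+1},
\]
where $\hw_n$ is the uniform exponent recalled in Section~\ref{sec: notions}. Davenport and Schmidt~\cite{DS} proved, for transcendental real $\xi$ and $n\geq4$, that
\begin{equation}\label{eq: DS}
\hw_n(\xi)\leq 2n-1,\qquad \hl_n(\xi)\leq\frac1{\lfloor n/2\rfloor},\qquad \tau_{n+1}(\xi)\geq \frac{1}{\hl_n(\xi)}+1 .
\end{equation}
The first inequality is Gelfond's transcendence criterion in bounded degree. The other two give their theorem on approximation by algebraic integers. For almost every $\xi$, the exponents $\hw_n$, $1/\hl_n$ and $\tau_n$ are all equal to $n$.

For $n=2$, Roy~\cite{Roy1,Roy2} found the extremal values. For large $n$, the bounds~\eqref{eq: DS} were improved by bounded amounts, see for instance~\cite{Laurent,BuSch}, until Po\"els and Roy~\cite{PR} and Po\"els~\cite{Poels} obtained
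\begin{equation}\label{eq: PR}
\frac1{\hl_n(\xi)}\geq \frac n2+\frac{1-\log2}{2}\sqrt n+\frac13,\qquad \hw_n(\xi)\leq 2n-\frac13n^{1/3},
\end{equation}
the latter for $n$ large. In Wirsing's problem itself, the constant $1/2$ was raised by Badziahin and Schleischitz~\cite{BaSch} and by Po\"els~\cite{Poels2}. Those methods do not change the leading terms in~\eqref{eq: DS}.

The same exponents are studied over $\F_q((1/T))$; see Bell and Bugeaud~\cite{BB}. There Roth's theorem fails, as Mahler~\cite{Mahler} showed with the root $\sum_kT^{-p^k}$ of an Artin--Schreier equation. Our examples are built from series of this kind.

\section{Main Results}

\subsection{Preliminary Notions}\label{sec: notions}

Throughout, $(\cO,K)$ is either $(\Z,\R)$ or $(\F_q[T],\F_q((1/T)))$. In the second case we normalize $|T|=e$. The words algebraic and transcendental refer to the fraction field of $\cO$, and an algebraic integer is an element integral over $\cO$. The height $H(P)$ of a polynomial is the largest absolute value of its coefficients. The height $H(\alpha)$ of an algebraic element is the height of its minimal polynomial in $\cO[x]$.

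\begin{definition-nono}
Let $\xi\in K$ be transcendental.
\begin{itemize}
\item $w_n(\xi)$ is the supremum of the $w$ such that $|P(\xi)|\leq H(P)^{-w}$ for infinitely many $P\in\cO[x]$ of degree at most $n$.
\item $\hw_n(\xi)$ is the supremum of the $w$ such that, for all large $H$, some non-zero $P\in\cO[x]$ of degree at most $n$ has $H(P)\leq H$ and $|P(\xi)|\leq H^{-w}$.
\item $\hw^*_n(\xi)$ is the supremum of the $w$ such that, for all large $H$, some algebraic $\alpha$ of degree at most $n$ has $H(\alpha)\leq H$ and $|\xi-\alpha|\leq H(\alpha)^{-1}H^{-w}$.
\item $\hl_n(\xi)$ is the supremum of the $\lambda$ such that, for all large $H$, some non-zero $(y_0,\dots,y_n)\in\cO^{n+1}$ has $|y_0|\leq H$ and $\max_k|y_0\xi^k-y_k|\leq H^{-\lambda}$.
\item $\tau_n(\xi)$ is the supremum of the $\tau$ such that $|\xi-\alpha|\leq H(\alpha)^{-\tau}$ for infinitely many algebraic integers $\alpha$ of degree at most $n$.
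\end{itemize}
\end{definition-nono}

\subsection{Optimality in Positive Characteristic}

The following theorem shows that the leading terms in~\eqref{eq: DS} cannot be improved over function fields.

\begin{theoremAlph}\label{thm: A}
Let $K=\F_q((1/T))$ have characteristic $p$, and let $J=p^l$ with $l\geq2$. Put
\[ n=J^2+J-1,\qquad N=2J^2-pJ-1. \]
There is a transcendental $\xi\in K$ with the following properties.
\begin{enumerate}[(i)]
\item $\hw_n(\xi)\geq 2n-3\sqrt n$.
\item $1/\hl_N(\xi)\leq N/2+(p+1)\sqrt N$.
\item $\tau_N(\xi)\leq N/2+(p+1)\sqrt N$.
\end{enumerate}
\end{theoremAlph}

\begin{remark}
The series $\xi$ is explicit. By $(ii)$ and $(iii)$, the term of order $\sqrt n$ in the bound of Po\"els and Roy is the most that can be gained by an argument valid in all characteristics.
\end{remark}

\subsection{Gelfond's Criterion for Irreducible Polynomials}

The polynomials which give Theorem~\ref{thm: A}$(i)$ are reducible. The next result shows that this is necessary.

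\begin{theoremAlph}\label{thm: B}
Let $K=\R$ or $\F_q((1/T))$, let $\xi\in K$ be transcendental, and let $n\geq400$. For every $w>15n/8$, there are arbitrarily large $H$ such that $|P(\xi)|>H^{-w}$ for all irreducible $P\in\cO[x]$ with $\deg P\leq n$ and $H(P)\leq H$. In particular,
\[ \hw_n^*(\xi)\leq \frac{15}{8}\,n. \]
\end{theoremAlph}

To our knowledge, this is the first bound for $\hw_n^*$, valid for all transcendental $\xi$, with a leading constant less than $2$.

\subsection{Points Close to the Bound}

Our last theorem describes what happens when $\hw_n$ is close to $2n$.

\begin{theoremAlph}\label{thm: C}
Let $K=\R$ or $\F_q((1/T))$, let $\xi\in K$ be transcendental, and let $n\geq400$ and $0<\d\leq1/400$. Suppose $\hw_n(\xi)>(2-\d)n$. Then the integer $m=\lfloor300\d^2n\rfloor$ satisfies
\[ m\geq1\qquad\text{and}\qquad w_m(\xi)\geq \frac45\,n. \]
In particular, for every transcendental $\xi\in K$ and every $n\geq500$,
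\begin{equation}\label{eq: sqrt}
\hw_n(\xi)\leq 2n-\frac{\sqrt n}{18}.
\end{equation}
\end{theoremAlph}

Over $\R$, inequality~\eqref{eq: sqrt} improves the second bound in~\eqref{eq: PR} for large $n$. Po\"els suggested in~\cite{Poels} that a gain of order $\sqrt n$ might be possible. Combining Theorems~\ref{thm: A} and~\ref{thm: C}, we get the following.

\begin{corollary}
Let $K=\F_q((1/T))$ have characteristic $p$, and let $n=p^{2l}+p^l-1\geq500$ with $l\geq2$. Then
\[ 2n-3\sqrt n\leq \sup_{\xi}\hw_n(\xi)\leq 2n-\frac{\sqrt n}{18}, \]
where the supremum is taken over the transcendental $\xi\in K$.
\end{corollary}

\subsection{Paper Organization and Overview of Proofs}

The applications are given in Section~\ref{sec: applications}. In Section~\ref{sec: syzygies}, we bound the degree and the height of the smallest relation $A_1P_1+A_2P_2+A_3P_3=0$ among three polynomials which are small at $\xi$.

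Theorem~\ref{thm: B} is proved in Section~\ref{sec: irreducible} by a descent. Suppose the three polynomials nearly attain Gelfond's bound and $P_2,P_3$ are much smaller at $\xi$ than $P_1$. Then $A_1$ has low degree and is itself small at $\xi$. The polynomials $A_1$ obtained at successive scales violate Gelfond's criterion in their own degree.

In Section~\ref{sec: structure} we deduce Theorem~\ref{thm: C}. When $\hw_n$ is close to $2n$, each good polynomial has an irreducible factor $G$ of degree close to $n$. By Theorem~\ref{thm: B}, the heights of these factors have large gaps. We show that such a gap can only be bridged by products involving a high power of a polynomial $A$ of very small degree.

In Section~\ref{sec: construction} we realize this configuration and prove Theorem~\ref{thm: A}. The series follows an Artin--Schreier equation $G=0$ for a long time. The coefficients of a solution obey a linear recurrence over a finite field and are therefore periodic. This produces very good rational approximations, whose linear forms play the role of $A$. We then pass from $G$ to an equation obtained by adding $\pm A^J$, and repeat.

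\section{Applications to Diophantine Approximation}\label{sec: applications}

In this section $K=\R$.

\subsection{Dimension of Very Singular Points}

Bernik~\cite{Bernik} proved that, for $w\geq m$, the set $\{\xi: w_m(\xi)\geq w\}$ has Hausdorff dimension $(m+1)/(w+1)$. In Theorem~\ref{thm: C} we have $m+1\leq 600\d^2n$, so we obtain the following.

\begin{corollary}
For $n\geq400$ and $0<\d\leq1/400$, the set of transcendental $\xi\in\R$ with $\hw_n(\xi)>(2-\d)n$ has Hausdorff dimension at most $750\d^2$.
\end{corollary}

\subsection{Approximation by Algebraic Integers}

A transcendental real number $\xi$ is an \textbf{$S$-number} if there is $\Lambda$ such that $w_m(\xi)\leq\Lambda m$ for all $m$. By Bernik's formula, the real numbers which are not $S$-numbers form a set of Hausdorff dimension zero.

\begin{corollary}\label{cor: S}
For every $\Lambda\geq1$ there is $c>0$ with the following property. If $\xi$ is transcendental and $w_m(\xi)\leq\Lambda m$ for all $m$, then for all large $n$,
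\[ \hw_n(\xi)\leq(2-c)n,\qquad \tau_{n+1}(\xi)-1\geq \frac1{\hl_n(\xi)}\geq\Big(\frac12+c\Big)n. \]
\end{corollary}

\begin{proof}
Let $\d=\min\{1/400,1/(20\sqrt\Lambda)\}$. Since $300\Lambda\d^2<4/5$, Theorem~\ref{thm: C} gives $\hw_n(\xi)\leq(2-\d)n$ for all $n\geq400$.

We now use~\cite[Theorem 2.1]{BaSch}: if $n\geq4$, $1\leq k<(n-1)/2$ and $\lambda:=\hl_n(\xi)>1/(n-k)$, then
\[ \hw_{n-k}(\xi)\geq\frac{(n-k)\lambda+n-2k-1}{1-k\lambda}. \]
Put $\gamma=\d/8$ and suppose that $1/\lambda<(1/2+\gamma^2)n$ for some large $n$. The choice $k=\lfloor(1/2-\gamma)n\rfloor$ is admissible. Moreover $0<1-k\lambda\leq2\gamma(1+\gamma)+O(1/n)$, where positivity follows from~\eqref{eq: DS}. Hence
\[ \frac{\hw_{n-k}(\xi)}{n-k}\geq\frac{2}{(1+\gamma)(1+2\gamma)}-o(1)\geq2-6\gamma-o(1)>2-\d, \]
a contradiction. In view of~\eqref{eq: DS}, we may take $c=\gamma^2$.
\end{proof}

\section{Resultants and Syzygies}\label{sec: syzygies}

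In this section and the next two, we fix $n$ and a transcendental $\xi\in K$. Implied constants may depend on $n$ and $\xi$, and on $\d$ when it appears. The main result of the section is Proposition~\ref{prop: syzygy}.

\subsection{Heights and Values}

For non-zero $P\in\cO[x]$, let $h(P)$ be the logarithm of the Mahler measure of $P$ if $K=\R$, and let $h(P)=\log H(P)$ otherwise. Put
\[ v(P)=h(P)-\log|P(\xi)|. \]
Both $h$ and $v$ are additive on products, and $v$ vanishes on constants. In bounded degree,
\[ h(P)\geq0,\qquad h(P)=\log H(P)+O(1),\qquad v(P)\geq-O(1). \]

A \textbf{prime} is an irreducible element of $\cO[x]$ of positive degree, taken up to units. Two polynomials are \textbf{coprime} if no prime divides both. If $G$ is a prime and $h(P)<h(G)$, then $G$ and $P$ are coprime.

Let $f$ be a real function, unbounded above, on some set of primes of degree at most $n$. Only finitely many of these primes have bounded height. So there is a sequence $(F_k)$ in the set along which $h$ and $f$ increase strictly to infinity, and such that $f(F)\leq f(F_k)$ whenever $h(F)<h(F_{k+1})$. We call it a \textbf{record sequence} for $f$.

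The following estimate is the classical one used in~\cite{DS}.

\begin{lemma}\label{lem: resultant}
If $P,Q\in\cO[x]$ are non-zero, coprime and of degree at most $n$, then
\[ \min\{v(P),v(Q)\}\leq h(P)\deg Q+h(Q)\deg P+O(1). \]
\end{lemma}

\begin{proof}
We may assume that $P$ and $Q$ are not constant. The rows of the Sylvester matrix are the coefficient vectors of polynomials $x^kP$ and $x^kQ$, and its determinant is a non-zero element of $\cO$. By a column operation, we replace the column of constant terms by the column of values at $\xi$. Expanding the determinant gives
\[ 1\ll H(P)^{\deg Q}H(Q)^{\deg P}e^{-\min\{v(P),v(Q)\}}.\qedhere \]
\end{proof}

\subsection{The Smallest Syzygy}

The algebraic part of the next statement is well known; see~\cite{CSC}. Determinants formed from multiples of several good polynomials were used in this problem by Po\"els~\cite{Poels,Poels2}. The additional point here is that they control the height of the relation.

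\begin{proposition}\label{prop: syzygy}
Let $P_1,P_2,P_3\in\cO[x]$ be pairwise coprime and of degree exactly $n$. There are an integer $0\leq\mu\leq n/2$ and non-zero $A_1,A_2,A_3\in\cO[x]$ of degree at most $\mu$ such that $\sum_iA_iP_i=0$ and, for $i=1,2,3$,
\begin{equation}\label{eq: syzygy}
(n-2\mu)\big(h(A_i)+h(P_i)\big)\leq(n-\mu)\sum_jh(P_j)-\min_jv(P_j)+O(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $A=(A_1,A_2,A_3)$ be a non-zero relation of least degree $\mu=\max_i\deg A_i$, scaled so that its entries lie in $\cO[x]$ and have no common factor there. Counting unknowns and equations gives $\mu\leq n/2$. Since $\mu<n$ and the $P_i$ are pairwise coprime, no $A_i$ is zero.

Let $B$ be a relation of degree less than $n-\mu$. The cross product $A\times B$ is a polynomial multiple of $(P_1,P_2,P_3)$ and has degree less than $n$, so it vanishes. Thus $B$ is a polynomial multiple of $A$.

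Let $M$ be the $3(n-\mu)\times(2n-\mu)$ matrix whose rows are the coefficient vectors of the $x^kP_j$, for $0\leq k<n-\mu$ and $j=1,2,3$. We have just shown that the vectors $x^kA$, for $0\leq k<n-2\mu$, form a basis of the relations among its rows. Let $M'$ be the matrix with these vectors as rows. Then $M$ has rank $2n-\mu$. By the duality of Pl\"ucker coordinates, there is $\kappa\neq0$ such that each maximal minor of $M$ is $\pm\kappa$ times the complementary maximal minor of $M'$. If $n=2\mu$, we read the latter as $1$.

The vector $A$ is non-zero modulo every prime element of $\cO$, so $M'$ has full rank modulo every prime element. Its maximal minors therefore have no common factor in $\cO$. It follows that $\kappa\in\cO$, and $|\kappa|\geq1$.

Fix $i$. The block of $M'$ with rows $x^kA_i$ has full rank, as it would for any non-zero polynomial over $K$ of degree at most $\mu$ in place of $A_i$. By homogeneity and compactness, it has a maximal minor of absolute value $\gg H(A_i)^{n-2\mu}$. The complementary minor of $M$ uses $\mu$ multiples of $P_i$, and $n-\mu$ multiples of each of the other two polynomials. Estimating it as in Lemma~\ref{lem: resultant}, we get
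\[ (n-2\mu)h(A_i)\leq\mu h(P_i)+(n-\mu)\sum_{j\neq i}h(P_j)-\min_jv(P_j)+O(1). \]
This is~\eqref{eq: syzygy}.
\end{proof}

\section{Descent for Irreducible Polynomials}\label{sec: irreducible}

This section is devoted to the following form of Theorem~\ref{thm: B}.

\begin{proposition}\label{prop: irreducible}
Let $n\geq400$. There are arbitrarily large $X$ such that every prime $F$ with $\deg F\leq n$ and $h(F)\leq X$ satisfies $v(F)<\frac{15}8nX$.
\end{proposition}

Suppose that this is false. Let $(F_k)$ be a record sequence for $v$ on the primes of degree at most $n$, and write $v(F_k)=\frac{15}8nx_k$. For large $k$, letting $X$ increase to $h(F_{k+1})$ gives
\begin{equation}\label{eq: chain}
h(F_{k+1})\leq x_k.
\end{equation}
By Lemma~\ref{lem: resultant} applied to $F_{k+1}$ and $F_{k+2}$, we have $\frac{15}8x_{k+1}\leq x_k+x_{k+1}+O(1)$. That is,
\begin{equation}\label{eq: gaps}
x_{k+1}\leq\tfrac87x_k+O(1).
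\end{equation}
In the rest of the section, $o(1)$ refers to $k\to\infty$.

\subsection{Small Polynomials of Lower Degree}

\begin{lemma}\label{lem: descent}
For each large $k$, there are real numbers $t=t_k$ and $\theta=\theta_k$ with
\[ \frac18\leq t\leq\frac27+o(1),\qquad 0\leq\theta\leq\frac2{9-8t}+o(1)<0.3, \]
and a non-zero $B_k\in\cO[x]$ of degree at most $\theta n$, such that
\begin{equation}\label{eq: Bk}
h(B_k)\leq\Big(\frac14+t-\theta\Big(\frac58-t\Big)+o(1)\Big)x_k,\qquad v(B_k)\geq\Big(\frac{15}8nt-2\Big)x_k.
\end{equation}
\end{lemma}

\begin{proof}
Let $j$ be the least index with $x_j\geq\frac98x_k$, and write $x_j=(1+t)x_k$. The bounds on $t$ follow from~\eqref{eq: gaps}.

Fix three pairwise coprime linear polynomials. Multiplying $F_k,F_j,F_{j+1}$ by suitable powers of these, we obtain pairwise coprime $P_1,P_2,P_3$ of degree exactly $n$. This changes $h$ and $v$ by $O(1)$. By~\eqref{eq: chain}, the numbers $\eta_i=h(P_i)/x_k$ satisfy, up to $o(1)$,
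\[ \eta_1\leq1,\qquad\eta_2\leq\tfrac98,\qquad\eta_3\leq1+t. \]
Apply Proposition~\ref{prop: syzygy}, and put $\theta=\mu/n$, $a_i=h(A_i)/x_k$ and $B_k=A_1$. Then~\eqref{eq: syzygy} reads
\begin{equation}\label{eq: normalized}
(1-2\theta)(a_i+\eta_i)\leq(1-\theta)(\eta_1+\eta_2+\eta_3)-\tfrac{15}8+o(1).
\end{equation}

Taking $i=3$ and using $a_3\geq0$, we find
\[ \tfrac{15}8\leq\tfrac{17}8(1-\theta)+\theta(1+t)+o(1). \]
So $\theta\leq2/(9-8t)+o(1)\leq14/47+o(1)<0.3$.

Taking $i=1$, we find
\[ (1-2\theta)a_1\leq\theta+(1-\theta)\big(\tfrac{17}8+t\big)-\tfrac{15}8+o(1)=(1-2\theta)\big(\tfrac14+t\big)-\theta\big(\tfrac58-t\big)+o(1). \]
This gives the bound on $h(B_k)$.

Finally, the right side of~\eqref{eq: normalized} is at most
\[ \tfrac54+t-\theta\big(\tfrac{25}8+t\big)+o(1)\leq(1-2\theta)\big(\tfrac54+t\big)+o(1). \]
Hence $h(A_i)+h(P_i)\leq1.6\,x_k$ for all $i$. Evaluating the relation at $\xi$, we get
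\[ \log|A_1(\xi)P_1(\xi)|\leq1.6\,x_k-v(F_j)+O(1). \]
Since $h\geq0$, it follows that $v(A_1)\geq v(F_j)-v(F_k)-1.6\,x_k-O(1)$. This gives the bound on $v(B_k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: B}}

\begin{proof}[Proof of Proposition~\ref{prop: irreducible}]
We run the argument of Gelfond's criterion on the sequence $(B_k)$. Note that $2/n\leq0.005$. By~\eqref{eq: Bk} and $t\geq1/8$,
\[ v(B_k)-0.61\,n\,h(B_k)\geq\big(1.265\,t-0.1575-o(1)\big)nx_k\longrightarrow\infty. \]
By additivity of $h$ and $v$, there are primes $G$ of arbitrarily large height with
\[ \deg G\leq0.3\,n,\qquad v(G)\geq0.61\,n\,h(G). \]

Since $v(B_k)\to\infty$, we also have $h(B_k)\to\infty$. Given such a $G$, let $k$ be the largest index with $h(B_k)<h(G)$. It tends to infinity with $h(G)$. By~\eqref{eq: Bk} and~\eqref{eq: gaps},
\[ h(G)\leq h(B_{k+1})\leq\Big(\frac{15}{28}+o(1)\Big)x_{k+1}\leq\Big(\frac{30}{49}+o(1)\Big)x_k\leq0.6125\,x_k. \]
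The polynomials $G$ and $B_k$ are coprime, so Lemma~\ref{lem: resultant} gives
\[ \min\{v(G),v(B_k)\}\leq0.3\,n\,h(B_k)+\theta n\,h(G)+O(1). \]
The right side is at most $0.6\,n\,h(G)+O(1)$, which is less than $v(G)$. It therefore bounds $v(B_k)$. Dividing by $nx_k$ and using~\eqref{eq: Bk}, we obtain
\[ \tfrac{15}8t-0.005\leq0.3\big(\tfrac14+t\big)+\theta(0.425+0.3\,t)+o(1). \]
With the bound on $\theta$, this becomes
\begin{equation}\label{eq: final}
1.575\,t-0.08\leq\frac{0.85+0.6\,t}{9-8t}+o(1).
\end{equation}
The left side of~\eqref{eq: final} is linear in $t$, and the fraction is convex on $[1/8,2/7]$. At $t=1/8$ their values are $0.116875$ and $0.115625$. At $t=2/7$ they are $0.37$ and $0.152\ldots$. So~\eqref{eq: final} fails for large $k$, a contradiction.
\end{proof}

The first assertion of Theorem~\ref{thm: B} follows, because $v(P)\geq-\log|P(\xi)|$ and $h(P)=\log H(P)+O(1)$. For the second, note that if $P$ is the minimal polynomial of $\alpha$ and $|\xi-\alpha|\leq1$, then $|P(\xi)|\ll H(\alpha)|\xi-\alpha|$. \qed

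\section{The Structure of Points Close to the Bound}\label{sec: structure}

We now prove Theorem~\ref{thm: C}. Let $n\geq400$ and $0<\d\leq1/400$, and assume $\hw_n(\xi)>(2-\d)n$. Then there is $\d'<\d$ such that, for each large $X$, we can choose a non-zero $P_X\in\cO[x]$ with
\begin{equation}\label{eq: PX}
\deg P_X\leq n,\qquad h(P_X)\leq X,\qquad v(P_X)\geq(2-\d')nX.
\end{equation}

\subsection{Large Prime Factors}

We call a prime $G$ \textbf{large} if $(1-\d)n<\deg G\leq n$, and we put
\[ \sigma(G)=v(G)-nh(G). \]
The next lemma is a variant of arguments in~\cite{BuSch} and~\cite[Section 5]{Poels}.

\begin{lemma}\label{lem: large}
For large $X$, we can write $P_X=GC$, where $G$ is a large prime and
\[ \deg C<\d n,\qquad v(C)\leq(1+\d)nh(C)+O(1),\qquad\sigma(G)\geq(1-2\d)nX. \]
\end{lemma}

\begin{proof}
Let $F$ be a prime of degree $d\leq(1-\d)n$ and of large height. It is coprime to $P_{h(F)-1}$. By Lemma~\ref{lem: resultant},
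\[ \min\{v(F),v(P_{h(F)-1})\}\leq(n+d)h(F)+O(1). \]
Since $n+d\leq(2-\d)n$, inequality~\eqref{eq: PX} shows that the minimum is $v(F)$. By additivity, $v(C)\leq(n+d)h(C)+O(1)$ for every $C$ of degree at most $n$ whose prime factors have degree at most $d$.

Comparing with~\eqref{eq: PX}, we see that $P_X$ has a large prime factor $G$. The cofactor $C$ has degree less than $\d n$, so it satisfies the stated bound. Finally,
\[ \sigma(G)\geq(2-\d')nX-(1+\d)n\big(X-h(G)\big)-nh(G)-O(1)\geq(1-2\d)nX.\qedhere \]
\end{proof}

Let $(G_k)$ be a record sequence for $\sigma$ on the large primes, and put $h_k=h(G_k)$. The values $v(G_k)$ are increasing. For large $k$, Lemma~\ref{lem: large} with $X$ increasing to $h_{k+1}$, and Lemma~\ref{lem: resultant}, give
\begin{equation}\label{eq: Gk}
nh_k+(1-2\d)nh_{k+1}\leq v(G_k)\leq nh_k+nh_{k+1}+O(1).
\end{equation}

\begin{lemma}\label{lem: gap}
There are infinitely many $k$ with $h_k<0.9\,h_{k+1}$.
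\end{lemma}

\begin{proof}
Otherwise~\eqref{eq: Gk} gives $v(G_k)\geq(1.9-2\d)nh_{k+1}>\frac{15}8nh_{k+1}$ for all large $k$. Every large $X$ lies in some $[h_k,h_{k+1})$, so this contradicts Proposition~\ref{prop: irreducible}.
\end{proof}

\subsection{Bridging a Gap}

Fix a large $k$ as in Lemma~\ref{lem: gap}. Put $Y=h_{k+1}$ and $\Delta=Y-h_k>Y/10$.

\begin{lemma}\label{lem: cofactors}
Let $r\in\{3,11\}$ and $X=(1-r\d)Y$. Then $P_X=G_kC_r$, where $\deg C_r<\d n$, $h(C_r)\leq\Delta-r\d Y$, and
\[ n\big(\Delta-(2r+1)\d Y\big)-O(1)\leq v(C_r)\leq n\big(\Delta-(r-1)\d Y\big)+O(1). \]
\end{lemma}

\begin{proof}
Write $P_X=GC_r$ as in Lemma~\ref{lem: large}. Then
\[ v(G)\geq nh(G)+(1-13\d)nY\geq n\big(h(G)+h_k\big)+\d nY. \]
Since $h(G)\leq(1-3\d)Y$, inequality~\eqref{eq: Gk} gives the same lower bound for $v(G_k)$. By Lemma~\ref{lem: resultant}, the primes $G$ and $G_k$ are not coprime. So $G=G_k$, and $h(C_r)\leq X-h_k=\Delta-r\d Y$.

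The upper bound for $v(C_r)$ now follows from Lemma~\ref{lem: large}. For the lower bound, \eqref{eq: PX} and~\eqref{eq: Gk} give
\[ v(C_r)\geq(2-\d)(1-r\d)nY-nh_k-nY-O(1).\qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{thm: C}}

We keep the notation above. Let $A$ be a prime factor of $C_3C_{11}$ for which $v(A)$ is maximal. Write $C_r=A^{j_r}E_r$ with $j_r\geq0$ and $E_r$ coprime to $A$. By Lemma~\ref{lem: resultant}, each prime factor $F$ of $E_r$ satisfies
\[ v(F)\leq h(F)\deg A+h(A)\deg F+O(1). \]
The polynomials $A$ and $E_r$ have degree less than $\d n$, and $h(A),h(E_r)\leq Y$. Summing over $F$, we get
\begin{equation}\label{eq: Er}
-O(1)\leq v(E_r)\leq2\d nY+O(1).
\end{equation}

By Lemma~\ref{lem: cofactors}, the difference $v(C_3)-v(C_{11})$ lies between $3\d nY$ and $21\d nY$, up to $O(1)$. With~\eqref{eq: Er}, this gives
\[ \d nY-O(1)\leq(j_3-j_{11})v(A)\leq23\d nY+O(1). \]
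Hence $j_3\neq j_{11}$, and so $v(A)\leq23\d nY+O(1)$. On the other hand,
\begin{equation}\label{eq: jA}
j_3v(A)=v(C_3)-v(E_3)\geq n(\Delta-9\d Y)-O(1)\geq0.0775\,nY-O(1).
\end{equation}
For large $k$, we conclude that $j_3>1/(300\d)$. Therefore
\[ 1\leq\deg A\leq\frac{\d n}{j_3}<300\d^2n. \]

By~\eqref{eq: jA}, $v(A)\to\infty$ as $k\to\infty$, so infinitely many different primes $A$ occur. Since $j_3h(A)\leq\Delta-3\d Y$, they satisfy
\[ \frac{v(A)}{h(A)}\geq\frac{\Delta-9\d Y}{\Delta-3\d Y}\,n-o(1)\geq\frac{0.0775}{0.0925}\,n-o(1)\geq0.83\,n. \]
Thus $m=\lfloor300\d^2n\rfloor\geq1$ and $w_m(\xi)\geq0.83\,n-1\geq4n/5$.

For~\eqref{eq: sqrt}, let $n\geq500$ and take $\d=1/(18\sqrt n)\leq1/400$. Then $300\d^2n<1$, so the inequality $\hw_n(\xi)>(2-\d)n$ is impossible. \qed

\section{Extremal Series in Positive Characteristic}\label{sec: construction}

In this section we prove Theorem~\ref{thm: A}. We have $\cO=\F_q[T]$, $J=p^l$ with $l\geq2$, and we put $D=J^2$. Note that $pJ<D$.

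\subsection{Construction of the Series}

For $i\geq0$, let $\e_i\in\{0,1\}$ be the parity of $i$, and consider the additive polynomial
\[ L_i(x)=x^D+x^{pJ}+\e_ix^J+x. \]
Under composition, the additive polynomials over $\F_p$ form the ring $\F_p[\Phi]$, where $\Phi(x)=x^p$. In this ring $L_i=\Phi^{2l}+\Phi^{l+1}+\e_i\Phi^l+1$ has constant term $1$. As $\F_p$ is finite, there is $M>2l$ such that $L_0$ and $L_1$ both divide $1-\Phi^M$. So there is an additive polynomial $B_i$ over $\F_p$, with lowest term $x$ and degree $p^{(i+1)M}/D$, such that
\[ L_i(B_i(x))=x-x^{p^{(i+1)M}}. \]

Define $a_0=1$, $a_{i+1}=p^{(i+1)M}a_i$, and
\[ \pi_i=T^{-Da_i},\qquad S_i=\sum_{k<i}B_k(\pi_k),\qquad\zeta=\lim_{i\to\infty}S_i. \]
For $i\geq1$, $S_i$ is a polynomial in $1/T$ of degree exactly $a_i$, without constant term. Also
\begin{equation}\label{eq: basic}
L_i(B_i(\pi_i))=\pi_i-\pi_{i+1},\qquad|\zeta-S_i|=e^{-Da_i},\qquad a_i=o(a_{i+1}).
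\end{equation}
The series of Theorem~\ref{thm: A} is $\xi=\zeta/T$. The exponents $\hw_n$ and $\hl_N$ take the same values at $\xi$ and at $\zeta$, so we work with $\zeta$. In this section $v$ is defined by evaluation at $\zeta$.

Consider the polynomials in $x$
\[ \ell_i=x-S_i,\qquad Z_i=L_i(\ell_i)-\pi_i. \]
Since $\ell_{i-1}=\ell_i+B_{i-1}(\pi_{i-1})$, the first identity in~\eqref{eq: basic} gives
\begin{equation}\label{eq: recursion}
Z_{i-1}=L_{i-1}(\ell_i)-\pi_i,\qquad Z_i-Z_{i-1}=(\e_i-\e_{i-1})\ell_i^J=\pm\ell_i^J.
\end{equation}

\begin{lemma}\label{lem: AG}
For $i\geq1$, we have $Z_i=L_i(x)-R_i$, where $R_i$ is a polynomial in $1/T$ of degree exactly $Ja_i$. The polynomials $A_i=T^{a_i}\ell_i$ and $G_i=T^{Ja_i}Z_i$ lie in $\cO[x]$, and
\[ h(A_i)=a_i,\qquad v(A_i)=Da_i,\qquad h(G_i)=Ja_i,\qquad v(G_i)=JDa_{i+1}. \]
The series $\zeta$ is transcendental.
\end{lemma}

\begin{proof}
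We have $R_0=T^{-D}$, and $R_i=R_{i-1}\pm S_i^J$ by~\eqref{eq: recursion}. This gives the degree of $R_i$ and the heights. The value $v(A_i)$ is read off from~\eqref{eq: basic}.

Since $Z_k(\zeta)\to0$, summing~\eqref{eq: recursion} gives $Z_i(\zeta)=\sum_{k>i}\pm(\zeta-S_k)^J$. So $|Z_i(\zeta)|=e^{-JDa_{i+1}}$, which is the stated value of $v(G_i)$.

The polynomials $G_i$ have degree $D$, they do not vanish at $\zeta$, and $v(G_i)/h(G_i)\to\infty$. By Liouville's inequality, $\zeta$ is transcendental.
\end{proof}

\subsection{An Integral Linear Form}

Recall that $N=2D-pJ-1$. Fix a large $i$, and abbreviate $a=a_i$, $S=S_i$, $\ell=\ell_i$. The polynomials $Z_i$ and $Z_{i-1}$ are monic of degree $D$, and their derivatives are equal to $1$. By~\eqref{eq: recursion}, the polynomials $Z_i$, $Z_{i-1}$ and $\ell$ are pairwise coprime.

For an integer $m\geq J$ and $P\in\cO[x]$ of degree at most $N$, define
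\[ \vp_m(P)=T^{-ma}\sum_{Z_i(\alpha)=0}\frac{P(\alpha)}{\ell(\alpha)^m}\in\F_q(T). \]

\begin{proposition}\label{prop: integral}
We have $\vp_m(P)\in\cO$. If $P\equiv x^N\pmod T$, then $\vp_m(P)\neq0$.
\end{proposition}

\begin{proof}
Each $\ell(\alpha)$ is a root of the monic polynomial $L_i(x)-\pi_i$, whose constant term is a unit of $\F_q[T,1/T]$. Hence $\alpha$ and $1/\ell(\alpha)$ are integral over this ring, and $\vp_m(P)\in\F_q[T,1/T]$. Let $|\cdot|_T$ be the $T$-adic absolute value with $|T|_T=e^{-1}$, extended to an algebraic closure. It remains to show that $|\vp_m(P)|_T\leq1$, with equality when $P\equiv x^N\pmod T$.

By~\eqref{eq: recursion},
\[ \frac{P}{\ell^m}\Big(\frac1{Z_i}-\frac1{Z_{i-1}}\Big)dx=\pm\frac{P\,dx}{\ell^{m-J}Z_iZ_{i-1}}. \]
This differential is regular at infinity, because $N\leq2D-2$. The residue theorem gives
\begin{equation}\label{eq: residue}
T^{ma}\vp_m(P)=\sum_{Z_{i-1}(\beta)=0}\frac{P(\beta)}{(\beta-S)^m}\ \pm\ \operatorname*{Res}_{x=S}\frac{P\,dx}{\ell^{m-J}Z_iZ_{i-1}}.
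\end{equation}

We first bound the residue, by expanding in powers of $\ell$. Since $|S|_T=e^a$, the coefficient of $\ell^k$ in $P$ has $T$-adic absolute value at most $e^{(N-k)a}$. We have
\[ \frac1{Z_i}=-\frac1{\pi_i}\sum_{s\geq0}\Big(\frac{L_i(\ell)}{\pi_i}\Big)^s,\qquad|\pi_i|_T=e^{Da},\qquad\deg L_i=D. \]
So the coefficient of $\ell^k$ in $1/Z_i$ has $T$-adic absolute value at most $e^{-(D+k)a}$. By~\eqref{eq: recursion}, the same is true of $1/Z_{i-1}$. The residue is the coefficient of $\ell^{m-J-1}$ in $P/(Z_iZ_{i-1})$. Its $T$-adic absolute value is therefore at most
\begin{equation}\label{eq: residue bound}
e^{(N-2D-m+J+1)a}=e^{-ma}e^{-(p-1)Ja}<e^{-ma}.
\end{equation}

We turn to the sum in~\eqref{eq: residue}. By Lemma~\ref{lem: AG}, each root $\beta$ has $|\beta|_T=e^{Ja_{i-1}/D}<|S|_T$. Hence $|(1-\beta/S)^{-m}-1|_T\leq|\beta/S|_T$, and the sum equals
\begin{equation}\label{eq: main term}
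(-S)^{-m}\Big(\sum_\beta P(\beta)+\rho\Big),\qquad|\rho|_T\leq e^{(N+1)Ja_{i-1}/D-a}<1.
\end{equation}
The power sums of the $\beta$ are given by the expansion at infinity
\[ \sum_{k\geq0}x^{-k-1}\sum_\beta\beta^k=\frac{Z_{i-1}'}{Z_{i-1}}=\frac1{Z_{i-1}}=x^{-D}-x^{pJ-2D}+(\text{lower powers of }x). \]
Since $pJ-2D=-N-1$, for $P=\sum_kc_kx^k$ we get $\sum_\beta P(\beta)=c_{D-1}-c_N$. This is an element of $\cO$, and it is congruent to $-1$ modulo $T$ when $P\equiv x^N\pmod T$. As $|S^{-m}|_T=e^{-ma}$, the proposition follows from~\eqref{eq: residue}, \eqref{eq: residue bound} and~\eqref{eq: main term}.
\end{proof}

At the place at infinity, the form $\vp_m$ is close to a multiple of evaluation at $\zeta$.

\begin{lemma}\label{lem: archimedean}
Suppose $Ja_i\leq ma\leq Ja_{i+1}$. There is $\Omega\in K$ with $|\Omega|=e^{(D-1)ma}$ such that, for all $P\in\cO[x]$ of degree at most $N$,
\[ |\vp_m(P)-\Omega P(\zeta)|\leq H(P)e^{-ma}. \]
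\end{lemma}

\begin{proof}
We have $Z_i(x)=L_i(x-\zeta)+Z_i(\zeta)$. By Hensel's lemma, $Z_i$ has a root $\alpha_0\in K$ with $|\alpha_0-\zeta|=e^{-JDa_{i+1}}$. In particular $|\ell(\alpha_0)|=e^{-Da}$. The other roots $\alpha$ differ from $\alpha_0$ by the non-zero roots of $L_i$, which are algebraic over $\F_p$. So they satisfy $|\alpha|=|\ell(\alpha)|=1$, and they contribute at most $H(P)e^{-ma}$ to $\vp_m(P)$.

Put $\Omega=T^{-ma}\ell(\alpha_0)^{-m}$. The root $\alpha_0$ contributes $\Omega P(\alpha_0)$, and
\[ |\Omega|\,|P(\alpha_0)-P(\zeta)|\leq H(P)e^{(D-1)ma-JDa_{i+1}}\leq H(P)e^{-ma}.\qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{thm: A}}

$(i)$ The polynomials $G_{i-1}A_i^j$, for $0\leq j\leq J-1$, have degree at most $n=D+J-1$. By Lemma~\ref{lem: AG},
\[ h(G_{i-1}A_i^j)=Ja_{i-1}+ja_i,\qquad v(G_{i-1}A_i^j)=(J+j)Da_i. \]
Order them by $i$ and then by $j$. For large $i$ their heights increase, and the successor of $G_{i-1}A_i^j$ has $h=(j+1+o(1))a_i$. This includes the case $j=J-1$, where the successor is $G_i$.

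Given a large $X$, let $P=G_{i-1}A_i^j$ be the last of these polynomials with $h(P)\leq X$. Then
\[ \frac{-\log|P(\zeta)|}{X}\geq\frac{v(P)}X-1\geq\frac{(J+j)D}{j+1}-1-o(1)\geq2D-J-1-o(1). \]
Hence $\hw_n(\zeta)\geq2D-J-1=2n-3J+1\geq2n-3\sqrt n$.

\medskip
$(ii)$ Let $\Sigma$ be the set of numbers $s=ma_i$ with $i$ large and $Ja_i\leq s\leq Ja_{i+1}$. Since $a_i$ divides $a_{i+1}$, the ratio of two consecutive elements of $\Sigma$ is at most $1+1/J$. We will use the inequality
\begin{equation}\label{eq: exponent}
(D-1)(1+1/J)\leq D+J-1.
\end{equation}
For $s=ma_i\in\Sigma$, put $y_k=\vp_m(x^k)$ for $0\leq k\leq N$. By Proposition~\ref{prop: integral} and Lemma~\ref{lem: archimedean},
\[ y_k\in\cO,\qquad|y_0|=e^{(D-1)s},\qquad|y_0\zeta^k-y_k|\leq e^{-s}. \]
Given a large $H$, take the largest $s\in\Sigma$ with $e^{(D-1)s}\leq H$. By~\eqref{eq: exponent}, $e^{-s}\leq H^{-1/(D+J-1)}$. So $1/\hl_N(\zeta)\leq D+J-1$.

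\medskip
$(iii)$ Let $\alpha$ be an algebraic integer of degree $d\leq N$ and of large height, with $|\xi-\alpha|\leq1$. Let $F$ be its monic minimal polynomial, and put
\[ P(x)=T^dx^{N-d}F(x/T). \]
Then $P\in\cO[x]$ and $P\equiv x^N\pmod T$. Also $H(P)\asymp H(\alpha)$ and $|P(\zeta)|\ll H(\alpha)|\xi-\alpha|$.

Let $s=ma_i$ be the least element of $\Sigma$ with $e^s>H(P)$. By Proposition~\ref{prop: integral}, $|\vp_m(P)|\geq1$. By Lemma~\ref{lem: archimedean}, $|\vp_m(P)-\Omega P(\zeta)|<1$. Hence $|\Omega P(\zeta)|\geq1$. Since $s\leq(1+1/J)\log H(P)$, inequality~\eqref{eq: exponent} gives
\[ |P(\zeta)|\geq e^{-(D-1)s}\geq H(P)^{-(D+J-1)}. \]
Therefore $|\xi-\alpha|\gg H(\alpha)^{-(D+J)}$, and $\tau_N(\xi)\leq D+J$.

Finally $J\leq\sqrt N$, so
\[ D+J=\frac N2+\frac{(p+2)J+1}2\leq\frac N2+(p+1)\sqrt N. \]
This completes the proof of $(ii)$ and $(iii)$. \qed

\section{Conclusions and Open Problems}

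\subsection{The Real Case}

Corollary~\ref{cor: S} improves the bounds~\eqref{eq: DS} by a constant factor for $S$-numbers. We have not obtained such an improvement for all transcendental real numbers.

\begin{question}
Is there an absolute constant $c>0$ such that $\hw_n(\xi)\leq(2-c)n$ and $\tau_n(\xi)\geq(1/2+c)n$ for all large $n$ and all transcendental $\xi\in\R$?
\end{question}

By Theorem~\ref{thm: A}, a positive answer must use a property of $\Z$ which fails for $\F_q[T]$. The construction suggests which one. The rational function $S_{i+1}$ approximates a root of $G_i$ almost as well as Liouville's inequality allows, although its height is far larger than that of $G_i$. In characteristic zero, Roth's theorem excludes this for a fixed polynomial $G$. Here one would need a statement which is uniform in $G$.

\subsection{Irreducible Polynomials and Wirsing's Problem}

We do not expect the constant $15/8$ in Theorem~\ref{thm: B} to be optimal, and we do not know whether $\hw^*_n$ can exceed $n$ by a constant factor for large $n$.

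The series of Theorem~\ref{thm: A} are very well approximated by the roots of the polynomials $G_i$, so they do not give counterexamples to Wirsing's conjecture. They do show that in positive characteristic its analogue for algebraic integers fails by a factor tending to $2$.

\begin{question}
Does Wirsing's conjecture hold over $\F_q((1/T))$?
\end{question}

\end{document}
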